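\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{remark}[thm]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\jj}{\mathbf j}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title{\large\bf Complex Moments of Random Determinants}
\author{Claude}
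\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}

\begin{abstract}
Let $M_n$ be an $n\times n$ matrix with independent, identically distributed real subgaussian entries of mean zero and variance one, for example random signs. We obtain a complete asymptotic expansion of $\E|\det M_n|^s$ in powers of $1/n$ for all complex $s$ with $\Re(s)\ge0$, uniformly for $|s|$ up to a small power of $n$. In particular, $\log|\det M_n|$ converges in the mod-Gaussian sense. For non-real $s$, the moment may be smaller than the mean modulus of $|\det M_n|^s$ by an arbitrarily large power of $n$. To detect this cancellation, we approximate the law of $|\det M_n|$ by an explicit signed measure, with a stretched exponential error and with no smoothness assumption on the entries. We also expand the distribution function of $\log|\det M_n|$ to all orders in $1/n$, and we find the exact rate in Benford's law for $\det M_n$. In base $b$ this rate is a constant times $n^{-\pi^2/(\log b)^2}$.

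\medskip
\noindent{\bf Keywords:} random determinants, complex moments, mod-Gaussian convergence, Edgeworth expansions, Riesz distributions

\medskip
\noindent{\bf 2020 Mathematics Subject Classification.} 60B20, 60E10, 60F05
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Moments of determinants are among the oldest topics in random matrix theory, going back to the work of Szekeres and Tur\'an \cite{ST} on the maximal determinant problem. Let $\xi$ be a real random variable with mean zero and variance one, and let $M_n$ be an $n\times n$ matrix whose entries are independent copies of $\xi$. The second moment of $\det M_n$ equals $n!$. The fourth moment was found by Nyquist, Rice and Riordan \cite{NRR} (see also \cite{Dembo}), and the sixth by Beck, Lv and Potechin \cite{BLP,BLP2}. These computations expand the determinant over permutations, so they require an even integer exponent.

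When $\xi$ is Gaussian, $|\det M_n|$ is a product of independent chi variables. For $\Re(s)>-1$, its moment of order $s$ is therefore
\begin{equation}\label{eq:gaussian}
\cG_n(s):=\prod_{k=1}^n\gamma_k(s),
\qquad
\gamma_k(s):=2^{s/2}\,\frac{\Gamma((k+s)/2)}{\Gamma(k/2)}.
\end{equation}
Stirling's formula gives $\log\gamma_k(s)=\frac s2\log k+\frac{s(s-2)}{4k}+O(k^{-2})$. Hence, locally uniformly in $s$,
\begin{equation}\label{eq:modgauss}
\cG_n(s)=((n-1)!)^{s/2}\,n^{s^2/4}\,\Phi(s)\bigl(1+O(n^{-1})\bigr),
\end{equation}
where the function $\Phi$ defined by this limit is holomorphic and has no zeros in $\Re(s)>-1$. On the imaginary axis, \eqref{eq:modgauss} is mod-Gaussian convergence in the sense of Jacod, Kowalski and Nikeghbali \cite{JKN}. Its analogue for random unitary matrices is the formula of Keating and Snaith \cite{KS}. Other ensembles whose determinants factor into independent variables are treated in \cite{Rouault,DHR}. For non-Gaussian entries no such factorization is available, and one is left with the following question.

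\begin{prob}\label{prob}
For non-Gaussian $\xi$, and in particular for random signs, determine the asymptotic behaviour of $\E|\det M_n|^s$ for complex $s$. Does mod-Gaussian convergence still hold?
\end{prob}

The corresponding central limit theorem is Girko's logarithmic law \cite{Girko}. Nguyen and Vu \cite{NV} proved it with the rate $(\log n)^{-1/3+o(1)}$, and asked whether another centering and scaling could give a polynomial rate. For weaker moment assumptions and further work on rates, see \cite{BPZ,LSSX}. The logarithmic law describes the moments at imaginary $s$ of size $(\log n)^{-1/2}$. More recently, Cipolloni and Landon \cite{CL} obtained asymptotics for joint moments of characteristic polynomials of matrices with independent entries, in their proof of convergence to Gaussian multiplicative chaos; see also \cite{CFG}. The exponents relevant to that problem are real. We know of no earlier solution of Problem~\ref{prob} for a non-Gaussian law.

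The difficulty with non-real exponents is visible in \eqref{eq:modgauss}: for fixed $a\geq0$ and $t\in\R$,
\begin{equation}\label{eq:loss}
|\cG_n(a+\ii t)|\asymp n^{-t^2/4}\,\cG_n(a).
\end{equation}
A comparison with the Gaussian ensemble which saves a fixed power of $n$ can therefore reach only a bounded range of $t$. To treat all $t$, we determine the law of $\log|\det M_n|$ more accurately than any power of $n$, although this law may be purely atomic.

\subsection{Main results}

Throughout, $\xi$ is subgaussian, that is, $\E\,\e^{c\xi^2}<\infty$ for some $c>0$. Put $\kappa:=\E\xi^4-3$. We write $X_1,\dots,X_n$ for the rows of $M_n$, $X$ for a further independent copy of a row, and $|\cdot|$ for the Euclidean norm. We set $x^s:=\e^{s\log x}$ for $x>0$, and $0^s:=0$ for all $s$. Define
\[
r_n(s):=\frac{\E|X|^s}{\gamma_n(s)}.
\]
For random signs, $r_n(s)=n^{s/2}/\gamma_n(s)$. Constants may depend on the law of $\xi$ and on the fixed parameters of each statement, and $n$ is always large in terms of these.

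Our first theorem solves Problem~\ref{prob} in the half-plane $\Re(s)\geq0$.

\begin{thm}\label{thm:moments}
There are real polynomials $P_1,P_2,\dots$, depending only on the law of $\xi$ and vanishing at $0$, such that for every integer $A\ge1$,
\begin{equation}\label{eq:main}
\E|\det M_n|^s
=\cG_n(s)\,r_n(s)^n
\left(1+\sum_{l=1}^{A-1}\frac{P_l(s)}{n^l}
+O\left(\frac{(1+|s|)^{202A}}{n^A}\right)\right),
\end{equation}
uniformly for $\Re(s)\ge0$ and $|s|\le n^{1/5000}$. Moreover,
\[
P_1(s)=\frac{\kappa^2}{16}\,s(s-2).
\]
In particular, uniformly in the same range,
\begin{equation}\label{eq:leading}
\E|\det M_n|^s\sim \e^{\kappa s(s-2)/8}\,\cG_n(s).
\end{equation}
\end{thm}

The numerical exponents have not been optimized. By \eqref{eq:modgauss} and \eqref{eq:leading}, mod-Gaussian convergence holds with limiting function $\e^{\kappa s(s-2)/8}\Phi(s)$.

The main term in \eqref{eq:main} has a simple meaning. Let $M_n^\sharp$ have rows $|X_k|\theta_k$, where the $\theta_k$ are uniform on the unit sphere, independent of each other and of $M_n$. Then
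\[
\E|\det M_n^\sharp|^s=\cG_n(s)r_n(s)^n,
\qquad
\log|\det M_n^\sharp|\overset{\mathrm d}{=}\sum_{k=1}^n\log|X_k|+\frac12\sum_{k=1}^{n-1}\log\beta_k,
\]
where all summands are independent and $\beta_k$ has the beta law with parameters $k/2$ and $(n-k)/2$. Let $F_n$ be the distribution function of this sum, with $\log0:=-\infty$.

\begin{thm}\label{thm:law}
For every integer $A\ge1$, uniformly in $x\in\R$,
\begin{equation}\label{eq:law}
\Pp(\log|\det M_n|\le x)
=F_n(x)+\sum_{l=1}^{A-1}\frac1{n^l}\,P_l\Bigl(-\frac{\mathrm d}{\mathrm dx}\Bigr)F_n(x)+O(n^{-A}).
\end{equation}
In particular,
\begin{equation}\label{eq:kolmogorov}
\sup_x\bigl|\Pp(\log|\det M_n|\le x)-F_n(x)\bigr|
=\frac{\kappa^2}{8n\sqrt{\pi\log n}}+O\left(\frac1{n\log n}\right).
\end{equation}
\end{thm}

Thus a polynomial rate of the kind sought in \cite{NV} holds once the normal law is replaced by $F_n$.

Leading digits are governed by moments at fixed imaginary exponents. Kontorovich and Miller \cite{KM} proved Benford's law for characteristic polynomials of random unitary matrices. For $\det M_n$ we obtain it with the exact rate. Here $\{\cdot\}$ denotes the fractional part.

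\begin{thm}\label{thm:benford}
Fix $b>1$ and put $\tau:=2\pi/\log b$. Then, with the supremum taken over intervals $I\subset[0,1)$,
\[
\sup_I\Bigl|\Pp\bigl(\det M_n\ne0,\ \{\log_b|\det M_n|\}\in I\bigr)-|I|\Bigr|
\sim\frac2\pi\,|\Phi(\ii\tau)|\,\e^{-\kappa\tau^2/8}\,n^{-\tau^2/4}.
\]
\end{thm}

The exponent $\tau^2/4$ is $1.86\ldots$ in base $10$ and $20.54\ldots$ in base $2$. The three theorems are proved in Subsection~\ref{sec:final}. They rest on two propositions, which we now describe. We use the parameters
\[
R:=n^{1/100},\qquad D:=\lfloor R^{1/10}\rfloor,\qquad
J:=\{j\in2\mathbb Z:4\le j\le D\}.
\]

\subsection{The law of the determinant via iterated row replacement}

Let $\theta$ be uniform on the unit sphere of $\R^n$ and independent of $X$. Let $\nu$ be the law of $X$, and let $\nu^\sharp$ be the law of $|X|\theta$. Expand the even entire function
\[
\psi(y):=\e^{y\cdot y/2}\,\E\cos(X\cdot y)=1+\psi_4(y)+\psi_6(y)+\cdots
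\]
into homogeneous polynomials. For $y\in\R^n$, put
\begin{equation}\label{eq:h}
h_j(y):=\psi_j(y)-|y|^j\,\E\psi_j(\theta),\qquad h:=\sum_{j\in J}h_j.
\end{equation}
Let $\mu$ be the signed measure on $\R^n$ with Fourier transform $h(y)\e^{-|y|^2/2}$. It is an Edgeworth approximation to the even part of $\nu-\nu^\sharp$.

For finite signed measures $\sigma_1,\dots,\sigma_n$ on $\R^n$, let $\langle\sigma_1,\dots,\sigma_n\rangle$ be the image of their product under $|\det|$. This is a signed measure on $[0,\infty)$, and it is symmetric and multilinear in the $\sigma_i$. An exponent inside the brackets denotes repetition, so that $\langle\nu^n\rangle$ is the law of $|\det M_n|$. Define
\begin{equation}\label{eq:Lambda}
\Lambda_n:=\sum_{d=0}^{D-1}\binom nd\bigl\langle\mu^d,(\nu^\sharp)^{n-d}\bigr\rangle.
\end{equation}

\begin{prop}\label{prop:replacement}
We have
\[
\sup_{x\ge0}\bigl|\Pp(|\det M_n|\le x)-\Lambda_n([0,x])\bigr|\ll n\,2^{-D}.
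\]
\end{prop}

This is proved in Subsection~\ref{sec:replacement}. Replacing rows one at a time is Lindeberg's method, which was applied to determinants in \cite{NV}. Projecting a few rows onto the kernel of the others, and using a normal approximation there, is an idea of Tao and Vu \cite{TV}. The improved accuracy of the central limit theorem along random directions was studied by Klartag and Sodin \cite{KlS} and by Bobkov \cite{Bobkov}.

We iterate the replacement, keeping each correction instead of estimating it. The comparison law $\nu^\sharp$ is chosen so that the correction has spherical mean zero. We show that, when $k$ rows have been treated, each correction has size at most $1/(2k)$ on the kernel of the remaining rows. This outweighs the at most $k$ choices for its position, and the iteration converges geometrically.

\subsection{Complex moments via Riesz distributions}

For $\Re(s)\ge0$ and $t\in\R$, put
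\[
\widehat\Lambda_n(s):=\int x^s\dd\Lambda_n(x),
\qquad
\cB_n(t):=\prod_{k=1}^n\left|\frac{\gamma_k(\ii t)}{\gamma_n(\ii t)}\right|.
\]

\begin{prop}\label{prop:mellin}
There are real polynomials $P_l$ with $P_l(0)=0$ and $P_1(s)=\kappa^2s(s-2)/16$ such that, for every $A\ge1$, uniformly for $\Re(s)\ge0$ and $|s|\le R$,
\begin{equation}\label{eq:mellin}
\widehat\Lambda_n(s)=\cG_n(s)r_n(s)^n
\left(1+\sum_{l=1}^{A-1}\frac{P_l(s)}{n^l}
+O\left(\min(1,|s|)\frac{(1+|s|)^{202A}}{n^A}\right)\right).
\end{equation}
Moreover, for all real $t$,
\begin{equation}\label{eq:global}
|\widehat\Lambda_n(\ii t)|\le2\,\cB_n(t)\max(1,|t|/R)^{D^2}.
\end{equation}
\end{prop}

This is proved in Subsection~\ref{sec:mellin}. The complex moments of each term of \eqref{eq:Lambda} can be read off exactly from its Fourier transform, as a pairing with a Riesz distribution on symmetric matrices \cite[Chapter~VII]{FK}. The factor $\cG_n(s)$ then appears before any absolute value is taken, so that the loss \eqref{eq:loss} does not occur. Najnudel and Wei \cite{NW} use a pairing with the Riesz distribution of the plane to avoid a similar loss for random Euler products.

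\section{Random vectors orthogonal to the rows}

For $1\le k\le n$, let $E_k$ be the orthogonal complement of $X_1,\dots,X_{n-k}$. Given these rows, let $v_k$ be uniform on the unit sphere of $E_k$. In particular, $v_n$ has the law of $\theta$. In this section we estimate the coordinates of $v_k$ and the characteristic function of $X$ in the direction $v_k$. All bounds are uniform in $k$. We write $p_r(y):=\sum_iy_i^r$, we let $G$ denote a standard Gaussian vector, and $\|\cdot\|_p$ with $p<\infty$ is the $L^p$ norm of a random variable.

\subsection{Preliminary results}

We use the following known results.

\begin{enumerate}
\item[(a)] \emph{Hanson--Wright inequality} \cite[Theorems~1.1 and~2.1]{RVHW}. For a fixed matrix $Q$ and $u>0$,
\[
\Pp\bigl(|X^TQX-\tr Q|>\sqrt u\,\|Q\|_{\mathrm{HS}}+u\|Q\|\bigr)\le2\e^{-cu}.
\]
If $\Pi$ is a fixed orthogonal projection of rank $k$, then $|\Pi X|-\sqrt k$ is subgaussian, uniformly in $\Pi$, $k$ and $n$.

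\item[(b)] \emph{Smallest singular value} \cite[Theorem~1.1]{RV}. Let $N_1\ge N_2$ and $\varepsilon>0$. The smallest singular value of an $N_1\times N_2$ matrix of independent copies of $\xi$ exceeds $\varepsilon(\sqrt{N_1}-\sqrt{N_2-1})$, except with probability $(C\varepsilon)^{N_1-N_2+1}+\e^{-cN_1}$.

\item[(c)] \emph{Structure of a random subspace} \cite[Theorem~4.3]{RV}. Let $1\le k<cn$. Except with probability $\e^{-cn}$, every unit vector $v\in E_k$ satisfies
\[
\dist(tv,\mathbb Z^n)\ge c\min(t,\sqrt n)
\qquad\text{for }0<t<c\sqrt n\,\e^{cn/k}.
\]

\item[(d)] \emph{Hypercontractivity} \cite[Chapter~5]{Janson}. If $q$ is a polynomial of degree at most $j$ and $p\ge2$, then $\|q(G)\|_p\le(p-1)^{j/2}\|q(G)\|_2$.
\end{enumerate}

Since $x\le\e^{x-1}$ and $\E|\Pi X|\le\sqrt k$, (a) implies that, for $p\ge0$,
\begin{equation}\label{eq:projmoment}
\E\bigl(|\Pi X|/\sqrt k\bigr)^p
\le\E\exp\Bigl(\frac p{\sqrt k}\bigl(|\Pi X|-\E|\Pi X|\bigr)\Bigr)\le\e^{Cp^2/k}.
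\end{equation}

\subsection{Delocalization and power sums}

Delocalization of normal vectors is studied in \cite{TV,NV2}. We need the following version, which includes an asymptotic formula for $p_4$.

\begin{lem}\label{lem:diagonal}
Let $R\le k\le n$, and let $\Pi$ be the orthogonal projection onto $E_k$. Except with probability $Cn\e^{-c\sqrt k}$, we have $\dim E_k=k$ and
\[
\Pi_{ii}=\frac kn\bigl(1+O(k^{-1/4})\bigr)\qquad(1\le i\le n).
\]
\end{lem}

\begin{proof}
We may assume $k<n$. Let $\Xi$ be the matrix with rows $X_1,\dots,X_{n-k}$. Let $x_i$ be its $i$th column, and let $\Xi_i$ be the matrix with this column deleted. We apply (b) to each $\Xi_i^T$, noting that $\sqrt{n-1}-\sqrt{n-k-1}\ge k/(2\sqrt n)$. Except with probability $Cn\e^{-ck}$, all the inverses $Q_i:=(\Xi_i\Xi_i^T)^{-1}$ exist and satisfy $\|Q_i\|\le\lambda:=Cn/k^2$.

On this event $\Xi$ has full rank and $\Pi=I-\Xi^T(\Xi\Xi^T)^{-1}\Xi$. Put $t:=\tr(\Xi\Xi^T)^{-1}$. Since $\Xi\Xi^T=\Xi_i\Xi_i^T+x_ix_i^T$, the Sherman--Morrison formula gives
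\[
\frac1{\Pi_{ii}}=1+x_i^TQ_ix_i,
\qquad
0\le\tr Q_i-t=\frac{x_i^TQ_i^2x_i}{1+x_i^TQ_ix_i}\le\lambda.
\]
In particular, $\|Q_i\|_{\mathrm{HS}}^2\le\lambda(t+\lambda)$. Now apply (a) conditionally on $\Xi_i$, with $u=\sqrt k$. Outside a further event of probability $2n\e^{-c\sqrt k}$, we obtain for all $i$
\begin{equation}\label{eq:invdiag}
\frac1{\Pi_{ii}}=1+t+O\bigl(\sqrt{u\lambda t}+u\lambda\bigr)
=1+t+O\bigl(k^{-1/4}(t+n/k)\bigr).
\end{equation}
As $\sum_i\Pi_{ii}=k$, the number $n/k$ lies between the smallest and the largest of the $1/\Pi_{ii}$. So it also satisfies \eqref{eq:invdiag}, which forces $1+t=(n/k)(1+O(k^{-1/4}))$. Substituting this into \eqref{eq:invdiag} proves the lemma.
\end{proof}

\begin{lem}\label{lem:shape}
For each $1\le k\le n$, the following holds except with probability $\exp(-R^{1/3})$. We have $\|v_k\|_\infty\le R/\sqrt n$, and if $k\ge\sqrt n$, then also
\[
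p_4(v_k)=\frac3n+O(n^{-9/8}),\qquad p_3(v_k)=O(n^{-5/8}).
\]
\end{lem}

\begin{proof}
Put $k_0:=\lceil R\rceil$. If $k\le k_0$, then $E_k\subset E_{k_0}$. The square of the $i$th coordinate of $v_k$ is then at most the $i$th diagonal entry of the projection onto $E_{k_0}$. By Lemma~\ref{lem:diagonal}, this is at most $2k_0/n\le R^2/n$.

Now let $k>k_0$, and condition on rows for which the conclusion of Lemma~\ref{lem:diagonal} holds. We may write $v_k=g/|g|$ with $g:=\Pi G/\sqrt k$. The coordinates of $g$ are centered Gaussian variables with variances $(1+O(k^{-1/4}))/n$. Also $|g|^2=1+O(k^{-1/4})$, except with probability $2\e^{-c\sqrt k}$. The bound for $\|v_k\|_\infty$ follows, outside a further event of probability $2n\e^{-cR^2}$.

We have $\E p_3(g)=0$ and $\E p_4(g)=(3/n)(1+O(k^{-1/4}))$. The Gaussian Poincar\'e inequality gives
\[
\Var p_3(g)\le\frac9k\sum_i\E g_i^4\ll\frac1{kn},
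\qquad
\Var p_4(g)\le\frac{16}k\sum_i\E g_i^6\ll\frac1{kn^2}.
\]
By (d) and Markov's inequality, each of $p_3(g)$ and $p_4(g)$ is within $k^{1/4}$ standard deviations of its mean, except with probability $\exp(-ck^{1/8})$. For $k\ge\sqrt n$, this gives the two remaining estimates. The exceptional probabilities add up to less than $\exp(-R^{1/3})$.
\end{proof}

\subsection{Decay of the characteristic function}

Put $\varphi(y):=\E\,\e^{\ii X\cdot y}$. For a unit vector $v$, define
\[
\mathcal I(v):=\int_{R/2}^{2^D}|\varphi(tv)|\,\frac{\mathrm dt}t.
\]

\begin{lem}\label{lem:decay}
For $1\le k\le n$, we have $\|\mathcal I(v_k)\|_2\le\e^{-R}$.
\end{lem}

\begin{proof}
We always have $\mathcal I(v)\le D$. Suppose first that $k<\sqrt n$. Let $\bar\xi$ be the difference of two independent copies of $\xi$. Since $\E\bar\xi^2=2$, there is a constant $C_0$ with $\Pp(1\le|\bar\xi|\le C_0)>0$. Using $1-\cos2\pi x\ge8\dist(x,\mathbb Z)^2$, we find
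\[
|\varphi(tv)|^2=\prod_i\E\cos(tv_i\bar\xi)
\le\exp\left(-8\,\E\dist\Bigl(\frac{t\bar\xi}{2\pi}v,\mathbb Z^n\Bigr)^2\right).
\]
On the event in (c), this is at most $\e^{-cR^2}$ for all unit $v\in E_k$ and $R/2\le t\le2^D$, because $C_02^D<\e^{c\sqrt n}$. The lemma follows in this case.

Suppose now that $k\ge\sqrt n$. Condition on $E_k$, let $\Pi$ be the projection onto it, and put $k':=\dim E_k\ge k$. Write $v_k=g/|g|$ with $g:=\Pi G/\sqrt{k'}$. Except with probability $2\e^{-ck}$ we have $1/2\le|g|\le2$, and then the Cauchy--Schwarz inequality gives
\[
\mathcal I(v_k)^2\le D\int_{R/4}^{2^{D+1}}|\varphi(tg)|^2\,\frac{\mathrm dt}t.
\]
Let $X'$ be an independent copy of $X$. Integrating first over $G$, and then applying (a) to $(X-X')/\sqrt2$, we obtain
\[
\E|\varphi(tg)|^2=\E\exp\left(-\frac{t^2|\Pi(X-X')|^2}{2k'}\right)\le\e^{-t^2/2}+2\e^{-ck}.
\]
Hence $\E\,\mathcal I(v_k)^2\ll D^2\e^{-cR^2}$.
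\end{proof}

\section{The law of the determinant via iterated row replacement}

We now use these estimates to show that $\mu$ is small on the kernel of the other rows, and that $\nu-\nu^\sharp-\mu$ is negligible there.

\subsection{Bounds for the Edgeworth polynomials}

\begin{lem}\label{lem:taylor}
For every unit vector $v\in\R^n$ and every $j\geq4$, we have $|\psi_j(v)|\le C$. If $\|v\|_\infty\le R/\sqrt n$, then $|\psi_j(v)|\le R^{-j}$. Moreover,
\begin{equation}\label{eq:hbound}
\|h_j(v_k)\|_p\le\frac{R^{-j}}k
\qquad(j\in J,\quad 1\le k\le n,\quad 2\le p\le2D).
\end{equation}
\end{lem}

\begin{proof}
The variables $X\cdot v$ are uniformly subgaussian, so $\psi(zv)$ is bounded for $|z|\le1$. Cauchy's estimate gives the first assertion.

Near $u=0$, the function $\log\E\,\e^{\ii u\xi}+u^2/2$ is holomorphic. Its even part is $\kappa u^4/24+O(|u|^6)$, and its odd part is $-\ii\,\E[\xi^3]u^3/6+O(|u|^5)$. Let $\|v\|_\infty\le R/\sqrt n$ and $|z|\le R$. Note that $\sum_i|v_i|^r\le(R/\sqrt n)^{r-2}$ for $r\ge2$. Summing over $u=zv_i$, we obtain $\psi(zv)=\e^{a_+}\cosh a_-$, where
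\[
a_+=\frac\kappa{24}z^4p_4(v)+O(R^{10}n^{-2}),
\qquad
a_-=O\bigl(R^3|p_3(v)|+R^8n^{-3/2}\bigr).
\]
Both quantities tend to zero, and therefore
\begin{equation}\label{eq:psi}
\psi(zv)=1+\frac\kappa{24}z^4p_4(v)+O\bigl(R^6p_3(v)^2+R^{12}n^{-2}\bigr)=1+O(R^8/n).
\end{equation}
Cauchy's estimate on $|z|=R$ gives the second assertion.

On the event of Lemma~\ref{lem:shape}, \eqref{eq:psi} shows that
\[
\sup_{|z|\le R}\left|\psi(zv_k)-1-\frac{\kappa z^4}{8n}\right|
\ll
\begin{cases}
R^8n^{-1}=n^{-0.92},&k<\sqrt n,\\
R^4n^{-9/8}=n^{-1.085},&k\ge\sqrt n.
\end{cases}
\]
In both cases the left-hand side is at most $1/(4k)$. Put $c_4:=\kappa/(8n)$, and $c_j:=0$ for $j>4$. Then $|\psi_j(v_k)-c_j|\le R^{-j}/(4k)$ on this event. The complementary event contributes at most
\[
C\exp\bigl(-R^{1/3}/(2D)\bigr)\le R^{-D}/(4n)
\]
to the $L^p$ norm. Hence $\|\psi_j(v_k)-c_j\|_p\le R^{-j}/(2k)$ for $j\in J$. Taking $k=n$, we also get $|\E\psi_j(\theta)-c_j|\le R^{-j}/(2n)$. These two bounds imply \eqref{eq:hbound}.
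\end{proof}

\subsection{The remainder in one direction}

Define the signed measure $\rho:=\nu-\nu^\sharp-\mu$. It has total mass zero. For a unit vector $v$, put
\[
\Delta(v):=\sup_{x\ge0}\bigl|\rho(\{y:|y\cdot v|\le x\})\bigr|.
\]

\begin{lem}\label{lem:edgeworth}
For $1\le k\le n$, we have $\|\Delta(v_k)\|_2\ll2^{-D}$.
\end{lem}

\begin{proof}
Let $\alpha_v$ be the law of $\pm X\cdot v$, with an independent uniform sign. Its Fourier transform is $\widehat\alpha_v(t)=\psi(tv)\e^{-t^2/2}=\Re\varphi(tv)$. Let $\omega_v$ be the signed measure on $\R$ with Fourier transform
\[
\widehat\omega_v(t)=\Bigl(1+\sum_{j\in J}\psi_j(v)t^j\Bigr)\e^{-t^2/2},
\]
and put $\delta(v):=\sup_x|(\alpha_v-\omega_v)((-\infty,x])|$.

Under the map $y\mapsto y\cdot v$, the image of $\nu^\sharp$ is $\E\alpha_\theta$, since $|X|\,\theta\cdot v$ has the same law as $X\cdot\theta$. By \eqref{eq:h}, the image of $\mu$ is $\omega_v-\E\omega_\theta$. Consequently,
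\[
\Delta(v)\le2\delta(v)+2\,\E\delta(\theta),
\]
and it suffices to prove that $\|\delta(v_k)\|_2\ll2^{-D}$ for all $k$.

Suppose that $\|v\|_\infty\le R/\sqrt n$. By Lemma~\ref{lem:taylor},
\begin{align*}
|\widehat\alpha_v(t)-\widehat\omega_v(t)|&\le2(t/R)^{D+1}&&(0\le t\le R/2),\\
|\widehat\omega_v(t)|&\le(1+t/R)^D\e^{-t^2/2}\le\e^{t-t^2/2}&&(t\ge0).
\end{align*}
In particular, the density of $\omega_v$ is bounded by an absolute constant. Esseen's smoothing inequality \cite[Section~XVI.3]{Feller} therefore gives
\[
\delta(v)\ll2^{-D}+\int_0^{2^D}|\widehat\alpha_v(t)-\widehat\omega_v(t)|\,\frac{\mathrm dt}t
\ll2^{-D}+\mathcal I(v).
\]

The measure with Fourier transform $t^j\e^{-t^2/2}$ has total variation at most $\sqrt{j!}$, the $L^2$ norm of the $j$th Hermite polynomial. So $\delta(v)\ll D^D$ for every unit vector $v$. By Lemmas~\ref{lem:shape} and~\ref{lem:decay},
\[
\|\delta(v_k)\|_2\ll2^{-D}+\e^{-R}+D^D\exp(-R^{1/3}/2)\ll2^{-D}.\qedhere
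\]
\end{proof}

\subsection{Projection onto the kernel of the other rows}\label{sec:kernel}

For an even real polynomial $q=\sum_\alpha q_\alpha y^\alpha$ on $\R^m$, let $\mu_q$ be the signed measure with Fourier transform $q(y)\e^{-|y|^2/2}$. Thus $\mu=\mu_h$. The density of $\mu_q$ with respect to the standard Gaussian measure is
\[
H_q:=\sum_\alpha(-1)^{|\alpha|/2}q_\alpha\mathrm{He}_\alpha,
\]
where the $\mathrm{He}_\alpha$ are the monic multivariate Hermite polynomials. If $q$ is homogeneous of degree $j$, then $\pm H_q$ is the orthogonal projection of $q$ onto the span of the $\mathrm{He}_\alpha$ with $|\alpha|=j$. In that case,
\begin{equation}\label{eq:hermite}
\|H_q(G)\|_2\le\|q(G)\|_2.
\end{equation}
If $U:\R^m\to\R^n$ is a linear isometry and $q$ is a polynomial on $\R^n$, then the image of $\mu_q$ under $U^T$ is $\mu_{q\circ U}$, as one sees from the Fourier transforms. For fixed $U$, define
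\[
w_j(U):=\|H_{h_j\circ U}(G)\|_2,\qquad w(U):=\|H_{h\circ U}(G)\|_2\le\sum_{j\in J}w_j(U).
\]

Now let $1\le m\le k\le n$ with $m\le D$. Take the rows $X_1,\dots,X_{n-k}$, together with $k-m$ further independent rows $|X_i'|\theta_i$ of law $\nu^\sharp$. Let $V$ be the $(n-m)$-dimensional volume of the parallelepiped which these rows span. Given the rows, let $U$ be a uniformly distributed isometry from $\R^m$ into the orthogonal complement of $X_1,\dots,X_{n-k},\theta_1,\dots,\theta_{k-m}$. If the rows are completed to a square matrix by $y_1,\dots,y_m\in\R^n$, then its determinant has absolute value
\begin{equation}\label{eq:base}
V\,|\det(U^Ty_1,\dots,U^Ty_m)|.
\end{equation}
This remains true when $V=0$.

\begin{lem}\label{lem:weights}
For each fixed unit vector $u\in\R^m$, the vector $Uu$ has the law of $v_k$. For $j\in J$ and $2\le p\le2D$,
\[
\|w_j(U)\|_p\le\frac1k\left(\frac{3D}{R^2}\right)^{j/2},
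\qquad
\|w(U)\|_p\le\frac1{2k}.
\]
\end{lem}

\begin{proof}
Condition on $X_1,\dots,X_{n-k}$. The joint law of the $\theta_i$ is invariant under the orthogonal maps which fix $E_k^\perp$ pointwise. Hence so is the law of $U$, and $Uu$ is uniform on the unit sphere of $E_k$.

In $\R^m$ we have $\E|G|^{2j}=m(m+2)\cdots(m+2j-2)\le(3D)^j$. Let $u$ now be uniform on the unit sphere of $\R^m$. By \eqref{eq:hermite}, homogeneity and Jensen's inequality,
\[
w_j(U)^p\le(3D)^{jp/2}\bigl(\E_uh_j(Uu)^2\bigr)^{p/2}\le(3D)^{jp/2}\,\E_u|h_j(Uu)|^p.
\]
Averaging over $U$ and using \eqref{eq:hbound} gives the bound for $w_j$. Summing over $j\in J$ gives the bound for $w$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:replacement}}\label{sec:replacement}

\begin{proof}
In $\langle\nu^n\rangle$, substitute $\nu=\nu^\sharp+\mu+\rho$ in the first position, then in the second, and so on. Stop expanding a term as soon as it contains one factor $\rho$ or $D$ factors $\mu$. The terms which are never stopped add up to $\Lambda_n$. Sorting the others by the position $k$ at which they stop, and using symmetry, we obtain
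\begin{align}
\langle\nu^n\rangle-\Lambda_n
={}&\sum_{k=D}^n\binom{k-1}{D-1}\bigl\langle\mu^D,(\nu^\sharp)^{k-D},\nu^{n-k}\bigr\rangle\notag\\
&+\sum_{d=0}^{D-1}\sum_{k=d+1}^n\binom{k-1}d\bigl\langle\mu^d,\rho,(\nu^\sharp)^{k-d-1},\nu^{n-k}\bigr\rangle.
\label{eq:telescope}
\end{align}
We evaluate each bracket on $[0,x]$. Let $Z_1,Z_2,\dots$ be independent standard Gaussian vectors in $\R^m$, independent of $(V,U)$.

For the first sum, take $m=D$. By \eqref{eq:base}, the value of the bracket is
\[
\E\Bigl[\prod_{i=1}^DH_{h\circ U}(Z_i)\,\mathbf 1_{\{V|\det(Z_1,\dots,Z_D)|\le x\}}\Bigr].
\]
By Lemma~\ref{lem:weights}, its modulus is at most $\E w(U)^D\le(2k)^{-D}$. Since $\binom{k-1}{D-1}\le k^D$, the first sum contributes at most $n2^{-D}$.

For the second sum, take $m=d+1$. Let $V'$ be the $d$-dimensional volume spanned by $Z_1,\dots,Z_d$, with $V'=1$ if $d=0$. Let $u\in\R^m$ be a unit vector orthogonal to $Z_1,\dots,Z_d$, with a uniform sign. Then $u$ is independent of $U$, so $Uu$ has the law of $v_k$. Moreover,
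\[
|\det(Z_1,\dots,Z_d,U^Ty)|=V'\,|y\cdot Uu|.
\]
The value of the bracket is therefore
\[
\E\Bigl[\prod_{i=1}^dH_{h\circ U}(Z_i)\;\rho\bigl(\{y:VV'|y\cdot Uu|\le x\}\bigr)\Bigr].
\]
The last factor has modulus at most $\Delta(Uu)$; when $VV'=0$ it equals $\rho(\R^n)=0$. By the Cauchy--Schwarz inequality and Lemmas~\ref{lem:edgeworth} and~\ref{lem:weights}, the bracket has modulus at most
\[
\bigl(\E w(U)^{2d}\bigr)^{1/2}\,\|\Delta(v_k)\|_2\ll(2k)^{-d}\,2^{-D}.
\]
Since $\binom{k-1}d\le k^d$, the second sum in \eqref{eq:telescope} contributes $O(n2^{-D})$.
\end{proof}

\section{Complex moments via Riesz distributions}

It remains to compute the complex moments of $\Lambda_n$ and to transfer them to $\det M_n$.

\subsection{Preliminary estimates}

We have $(\Gamma'/\Gamma)(k/2)=\log(k/2)+O(1/k)$, and $(\Gamma'/\Gamma)'(z)\ll1/k$ for $\Re(z)\ge k/4$. Taylor's formula therefore gives
\begin{equation}\label{eq:gamma}
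\log\gamma_k(s)=\frac s2\log k+O\left(\frac{(1+|s|)^2}k\right)
\qquad(k\ge1,\ \Re(s)\ge-1/2).
\end{equation}

\begin{lem}\label{lem:radial}
There are real polynomials $a_l$ of degree at most $2l$, with $a_1(s)=\kappa s(s-2)/8$, such that for every $A\ge1$,
\[
r_n(s)=1+\sum_{l=1}^{A-1}\frac{a_l(s)}{n^l}+O\left(\frac{(1+|s|)^{2A}}{n^A}\right),
\]
uniformly for $\Re(s)\ge0$ and $|s|\le R$. Every fixed integer power of $r_n(s)$ has an expansion of the same form. Moreover,
\begin{equation}\label{eq:rn}
r_n(s)^n=\exp\left(\frac{\kappa s(s-2)}8+O\left(\frac{(1+|s|)^4}n\right)\right).
\end{equation}
\end{lem}

\begin{proof}
Put $u:=|X|^2/n-1$. If $|u|\le n^{-1/4}$, then
\[
(1+u)^{s/2}=\sum_{m<2A}\binom{s/2}mu^m+O\bigl((1+|s|)^{2A}u^{2A}\bigr).
\]
By (a), the event $|u|>n^{-1/4}$ has probability at most $2\e^{-c\sqrt n}$. By the Cauchy--Schwarz inequality and \eqref{eq:projmoment}, its contribution to the expectation of either side is negligible.

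Now $\E u^m$ is a polynomial in $1/n$ divisible by $n^{-\lceil m/2\rceil}$, with $\E u=0$ and $\E u^2=(\kappa+2)/n$. Thus $n^{-s/2}\E|X|^s$ has an expansion of the stated form, with first coefficient $(\kappa+2)s(s-2)/8$. The same argument applies to $n^{-s/2}\gamma_n(s)$, with $\kappa=0$. Since $(1+|s|)^2/n\to0$, such expansions can be multiplied and divided. The case $A=2$ gives \eqref{eq:rn}.
\end{proof}

\begin{lem}\label{lem:beta}
For $0\le d\le n$ and real $t$,
\begin{equation}\label{eq:beta1}
|\cG_n(\ii t)r_n(\ii t)^{n-d}|\le\cB_n(t)\le1.
\end{equation}
For fixed $\tau>0$ and $m\ge1$,
\begin{equation}\label{eq:beta2}
\cB_n(t)\ll n^{-\tau^2/4}|t|^{-m}\qquad(|t|\ge\tau).
\end{equation}
Finally,
\begin{equation}\label{eq:beta3}
\cB_n(t)\,|t|^{D^2}\le|t|^{-D}\qquad(|t|\ge R).
\end{equation}
\end{lem}

\begin{proof}
The product formula for $\Gamma$ gives
\[
\left|\frac{\gamma_k(\ii t)}{\gamma_n(\ii t)}\right|^2=\prod_{l\ge0}\frac{1+t^2/(n+2l)^2}{1+t^2/(k+2l)^2}.
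\]
So each factor of $\cB_n(t)$ is at most $1$ and is non-increasing in $|t|$. For $k\le n-2$, the $k$th factor is at most $|\gamma_k(\ii t)/\gamma_{k+2}(\ii t)|\le k/|t|$.

The left-hand side of \eqref{eq:beta1} equals $\cB_n(t)\,|\gamma_n(\ii t)|^d\,\bigl|\E|X|^{\ii t}\bigr|^{n-d}$, which proves \eqref{eq:beta1}. For \eqref{eq:beta2}, bound each of the first $m$ factors by $m/|t|$, and the others by their values at $\tau$. The product of these values is $O(n^{-\tau^2/4})$, by \eqref{eq:modgauss} and \eqref{eq:gamma}. For \eqref{eq:beta3}, note that each of the first $\lfloor\sqrt R\rfloor$ factors is at most $|t|^{-1/2}$, and that $D^2\le R^{1/5}$.
\end{proof}

\subsection{Exact evaluation of the correction terms}

Let $1\le d<D$ and $\jj=(j_1,\dots,j_d)\in J^d$, and put $|\jj|:=j_1+\dots+j_d$. Let $U:\R^d\to\R^n$ be a uniformly distributed isometry. We define a polynomial on $d\times d$ matrices with rows $y_1,\dots,y_d$, and an associated function of $s$, by
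\begin{equation}\label{eq:T}
q_\jj(y_1,\dots,y_d):=\E\prod_{i=1}^dh_{j_i}(Uy_i),
\qquad
T_\jj(s):=\frac1{\cG_d(s)}\int|\det z|^s\dd\mu_{q_\jj}(z).
\end{equation}

\begin{lem}\label{lem:riesz}
The function $T_\jj$ is a real polynomial of degree at most $|\jj|/2$, and $T_\jj(0)=0$. For $\Re(s)\ge0$,
\begin{equation}\label{eq:exact}
\widehat\Lambda_n(s)=\cG_n(s)\left(r_n(s)^n+\sum_{d=1}^{D-1}\sum_{\jj\in J^d}\binom ndr_n(s)^{n-d}\,T_\jj(s)\right).
\end{equation}
\end{lem}

\begin{proof}
Apply the construction of Subsection~\ref{sec:kernel} with $k=n$ and $m=d$. By rotation invariance, $U$ is uniformly distributed and independent of $V$. Hence \eqref{eq:base} gives
\[
\int x^s\dd\bigl\langle\mu_{h_{j_1}},\dots,\mu_{h_{j_d}},(\nu^\sharp)^{n-d}\bigr\rangle(x)=\E[V^s]\,\cG_d(s)\,T_\jj(s).
\]
Again by \eqref{eq:base}, $\E[V^s]\cG_d(s)$ is the moment of order $s$ of the absolute determinant of a matrix with $d$ Gaussian rows and $n-d$ rows of law $\nu^\sharp$. This matrix differs from a Gaussian matrix only in the lengths of $n-d$ rows, and the lengths are independent of the directions. So the moment equals $\cG_n(s)r_n(s)^{n-d}$, and \eqref{eq:exact} follows.

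The polynomial $q_\jj$ is unchanged when the same orthogonal map is applied to all the $y_i$. By the first fundamental theorem of invariant theory, it has the form $\widetilde q((y_i\cdot y_l)_{i\le l})$, where $\widetilde q$ is real and homogeneous of degree $|\jj|/2$.

For a small symmetric matrix $B$, let $\mathcal N_B$ be the law of $(I+B)^{1/2}Z$, where $Z$ is a standard Gaussian $d\times d$ matrix. Then
\[
\widehat{\mathcal N}_B(y)=\exp\Bigl(-\frac12\sum_{i,l}(I+B)_{il}\,y_i\cdot y_l\Bigr),
\qquad
\int|\det z|^s\dd\mathcal N_B(z)=\det(I+B)^{s/2}\,\cG_d(s).
\]
Put $\mathcal D_{ii}:=-2\,\partial/\partial B_{ii}$, and $\mathcal D_{il}:=-\partial/\partial B_{il}$ for $i<l$. The operator $\mathcal D_{il}$ multiplies $\widehat{\mathcal N}_B(y)$ by $y_i\cdot y_l$. Hence $\mu_{q_\jj}=\widetilde q(\mathcal D)\mathcal N_B|_{B=0}$. The derivatives of the density of $\mathcal N_B$ have Gaussian decay, so we may differentiate under the integral sign to obtain
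\begin{equation}\label{eq:riesz}
T_\jj(s)=\widetilde q(\mathcal D)\det(I+B)^{s/2}\big|_{B=0}.
\end{equation}
The assertions about $T_\jj$ follow.
\end{proof}

Here $\det(I+B)^{s/2}$ is the Laplace transform of the Riesz distribution of parameter $-s/2$, so \eqref{eq:riesz} is the pairing mentioned in the introduction. Since $T_\jj$ is a polynomial, it can be bounded at complex points from its values at real points.

\begin{lem}\label{lem:Tbound}
For all $s\in\mathbb C$,
\begin{equation}\label{eq:Tbound}
\binom nd|T_\jj(s)|\le R^{-|\jj|/4}\min(1,|s|)\max(1,|s|/R)^{|\jj|/2}.
\end{equation}
For fixed $\jj$, the coefficients of $\binom ndT_\jj$ are rational functions of $n$ which vanish at infinity.
\end{lem}

\begin{proof}
Let $0\le s\le1$. The Cauchy--Schwarz inequality for fixed $U$, followed by H\"older's inequality and \eqref{eq:gamma}, gives
\begin{equation}\label{eq:Treal}
|T_\jj(s)|\le\frac{\cG_d(2s)^{1/2}}{\cG_d(s)}\,\E\prod_{i=1}^dw_{j_i}(U)
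\le C^d\prod_{i=1}^d\|w_{j_i}(U)\|_{2d}.
\end{equation}
By Lemma~\ref{lem:weights} with $k=n$, this is at most $(C/n)^d(3D/R^2)^{|\jj|/2}$.

By Bernstein's inequality, a polynomial of degree at most $m$ which is bounded by $1$ on $[0,1]$ is bounded by $(4|s|+3)^m$ at every $s\in\mathbb C$. Since $d\le|\jj|/4$, we deduce that for $|s|\le R$,
\[
\binom nd|T_\jj(s)|\le C^{|\jj|/4}(15D/R)^{|\jj|/2}\le R^{-|\jj|/4}.
\]
Schwarz's lemma inside this disc and the maximum principle outside it give \eqref{eq:Tbound}.

For the last assertion, note that $\psi_j$ is a polynomial in $p_3,\dots,p_j$ whose coefficients do not depend on $n$. Consider a product of power sums $p_r(Uy_i)$. Expand it, and group the terms according to which coordinate indices coincide. The number of terms in each group is a polynomial in $n$. Each mixed moment of the entries of a Haar orthogonal matrix is invariant under relabelling the indices, and is a rational function of $n$ for large $n$ \cite{CS}. Hence $\E\psi_j(\theta)$ and the coefficients of $q_\jj$ are rational in $n$. By \eqref{eq:T}, $T_\jj$ is obtained from $q_\jj$ by a linear map which does not depend on $n$. Finally, the coefficients of $\binom ndT_\jj$ tend to zero by \eqref{eq:Tbound}.
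\end{proof}

We next identify the terms of order $1/n$.

\begin{lem}\label{lem:first}
For every fixed $\jj\ne(4,4)$, the coefficients of $\binom ndT_\jj$ are $O(n^{-3/2})$. Moreover, coefficient by coefficient,
\[
\binom n2T_{(4,4)}(s)=\frac{\kappa^2s(s-2)}{16n}+O(n^{-2}).
\]
\end{lem}

\begin{proof}
If $d=1$, then $q_\jj=0$, because $h_j$ has spherical mean zero.

For a homogeneous polynomial $q$ of fixed degree $j$ on $\R^n$ and fixed $p\geq2$, polar coordinates and (d) give $\|q(\theta)\|_p\ll n^{-j/2}\|q(G)\|_2$. Now $\|p_r(G)\|_2$ is $O(\sqrt n)$ for odd $r$ and $O(n)$ for even $r$. Hence $\|p_r(\theta)\|_p$ is $O(n^{-1})$ for $r=3,4$, and $O(n^{-2})$ for $r\ge5$. For $j\ge6$, each term of $\psi_j$ is a multiple of $p_j$ or of a product of at least two of the $p_r$ with $r\ge3$. Therefore
\[
\|h_j(\theta)\|_p\ll n^{-2}\qquad(j\ge6).
\]
The polynomial
\[
h_4(y)=\frac\kappa{24}\left(p_4(y)-\frac{3|y|^4}{n+2}\right)
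\]
is harmonic, so $h_4=H_{h_4}$. Orthogonality of the Hermite polynomials gives $\E h_4(G)^2=(\kappa/24)^2(24n+O(1))$. Consequently,
\[
\E h_4(\theta)^2=\frac{\kappa^2}{24n^3}+O(n^{-4}),
\qquad
\|h_4(\theta)\|_p\ll n^{-3/2}.
\]
For fixed $d$, $j$ and $p$, the proof of Lemma~\ref{lem:weights} shows that $\|w_j(U)\|_p\ll\|h_j(\theta)\|_p$. The first assertion now follows from \eqref{eq:Treal}.

For unit vectors $y_1,y_2$ with $x=y_1\cdot y_2$, the addition theorem for spherical harmonics gives
\[
q_{(4,4)}(y_1,y_2)=\E h_4(\theta)^2\,\frac{(n+2)(n+4)x^4-6(n+2)x^2+3}{n^2-1}.
\]
Thus $q_{(4,4)}=\kappa^2(y_1\cdot y_2)^4/(24n^3)+O(n^{-4})$, coefficient by coefficient. In \eqref{eq:riesz}, the polynomial $(y_1\cdot y_2)^4$ contributes
\[
\frac{\mathrm d^4}{\mathrm dt^4}(1-t^2)^{s/2}\Big|_{t=0}=3s(s-2).
\]
Multiplying by $\binom n2\kappa^2/(24n^3)$ proves the second assertion.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:mellin}}\label{sec:mellin}

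\begin{proof}
There are at most $2^m$ tuples $\jj$ with $|\jj|=m$, and every tuple in \eqref{eq:exact} has $4\le|\jj|\le D^2$. So \eqref{eq:global} follows from \eqref{eq:exact}, \eqref{eq:beta1} and \eqref{eq:Tbound}.

Now let $\Re(s)\ge0$ and $|s|\le R$, and divide \eqref{eq:exact} by $\cG_n(s)r_n(s)^n$. By Lemma~\ref{lem:radial}, we have $|r_n(s)|^{-d}\le2$ for $d<D$. By \eqref{eq:Tbound}, the tuples with $|\jj|>400A$ therefore contribute at most
\[
2\min(1,|s|)\sum_{m>400A}(2R^{-1/4})^m\ll\min(1,|s|)\,n^{-A}.
\]
Only boundedly many tuples remain. For each of them, Lemmas~\ref{lem:riesz} and~\ref{lem:Tbound} give an expansion of $\binom ndT_\jj(s)$ in positive powers of $1/n$. Its coefficients and its remainder are real polynomials of degree at most $200A$ which vanish at $0$. Multiplying by the expansion of $r_n(s)^{-d}$ from Lemma~\ref{lem:radial}, we obtain \eqref{eq:mellin}.

The polynomials $P_l$ do not depend on $A$, by uniqueness of asymptotic expansions at each fixed $s$. Lemma~\ref{lem:first} gives the value of $P_1$.
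\end{proof}

\begin{remark}\rm
The value of $P_1$ can be checked against the formula of \cite{NRR},
\[
\E(\det M_n)^4=(n!)^2\sum_{j=0}^n\binom{n-j+2}2\frac{\kappa^j}{j!}
=\cG_n(4)\,\e^\kappa\Bigl(1-\frac{2\kappa}n+O(n^{-2})\Bigr).
\]
Here $r_n(4)=1+\kappa/(n+2)$. Dividing by $\cG_n(4)r_n(4)^n$ leaves $1+\kappa^2/(2n)+O(n^{-2})$, in agreement with $P_1(4)=\kappa^2/2$.
\end{remark}

\subsection{Passage from distribution functions to moments}

Put
\[
N:=\sqrt{n!},\qquad L:=R^{1/20},\qquad S:=R^{1/50}=n^{1/5000}.
\]
Then $SL=o(D)$ and $S^2\log n=o(L)$.

\begin{lem}\label{lem:transfer}
Let $f:[0,\infty)\to\mathbb C$ be a Borel function with $|f(x)|\le\max(1,x^S)$, whose total variation on $[\e^{-L},\e^L]$ is at most $\e^{2SL}$. Then
\[
\left|\E f(|\det M_n|/N)-\int f(x/N)\dd\Lambda_n(x)\right|\le\e^{-L/5}.
\]
\end{lem}

\begin{proof}
By Proposition~\ref{prop:replacement} and integration by parts, the range $\e^{-L}\le x/N\le\e^L$ contributes $O(n2^{-D}\e^{2SL})$, which is less than $\e^{-L}$. It remains to bound the two tails.

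Let $M^{(d)}$ have $d$ Gaussian rows and $n-d$ rows of law $\nu^\sharp$, all independent. Let $g\ge0$ be a Borel function. By \eqref{eq:base}, the Cauchy--Schwarz inequality and Lemma~\ref{lem:weights},
\begin{equation}\label{eq:variation}
\int g\dd|\Lambda_n|\le\sum_{d<D}\binom nd(2n)^{-d}\bigl\|g(|\det M^{(d)}|)\bigr\|_2
\le2\max_{d<D}\bigl\|g(|\det M^{(d)}|)\bigr\|_2.
\end{equation}

\emph{Upper tail.} The absolute determinant is the product of the distances from each row to the span of the preceding ones. Applying \eqref{eq:projmoment} to each row in turn gives $\E(|\det M_n|/N)^p\le n^{Cp^2}$ for $p\ge2$. The same bound holds for $M^{(d)}$, by \eqref{eq:projmoment} and \eqref{eq:gamma}, because $\E|\det M^{(d)}|^p=\cG_n(p)r_n(p)^{n-d}$. By \eqref{eq:variation}, it also holds for the measure $|\Lambda_n|$, with a larger $C$. Taking $p=S+2$, we see that the range $x/N>\e^L$ contributes at most $\e^{-2L}n^{CS^2}\le\e^{-L}$.

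\emph{Lower tail.} Put $u:=|X|^2/n-1$. For a suitable absolute constant $C$, we have
\[
(1+u)^{-1/4}\,\mathbf 1_{\{u\ge-1/2\}}\le1-u/4+Cu^2,
\]
and the right-hand side has expectation $1+O(1/n)$. Let $\mathcal E$ be the event that every row of $M^{(d)}$ of law $\nu^\sharp$ has squared length at least $n/2$. By (a), $\Pp(\mathcal E^c)\le2n\e^{-cn}$. Separating the lengths of the rows from their directions and using \eqref{eq:gamma} at $s=-1/2$, we get
\[
\E\bigl[(|\det M^{(d)}|/N)^{-1/2}\,\mathbf 1_{\mathcal E}\bigr]\le n^C.
\]
Markov's inequality and \eqref{eq:variation} now give $|\Lambda_n|([0,\e^{-L}N])\le n^C\e^{-L/4}$. By Proposition~\ref{prop:replacement}, a bound of the same form holds for $\Pp(|\det M_n|\le\e^{-L}N)$. Since $|f|\le1$ on $[0,1]$, this completes the proof.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:moments}, \ref{thm:law} and~\ref{thm:benford}}\label{sec:final}

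\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Let $\Re(s)\ge0$ and $|s|\le S$. The variation of $f(x)=x^s$ on $[\e^{-L},\e^L]$ is at most $2SL\,\e^{SL}\le\e^{2SL}$. So Lemma~\ref{lem:transfer} gives
\[
\bigl|\E|\det M_n|^s-\widehat\Lambda_n(s)\bigr|\le N^{\Re(s)}\e^{-L/5}.
\]
On the other hand, \eqref{eq:gamma} and \eqref{eq:rn} show that
\[
|\cG_n(s)r_n(s)^n|\ge N^{\Re(s)}\exp(-CS^2\log n).
\]
The ratio of the two right-hand sides is at most $\e^{-L/6}$, which is $O(n^{-A})$ for every $A$. Hence \eqref{eq:main} follows from Proposition~\ref{prop:mellin}. The case $A=1$, together with \eqref{eq:rn}, gives \eqref{eq:leading}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
By Proposition~\ref{prop:replacement}, we may replace the left-hand side of \eqref{eq:law} by $\Lambda_n([0,\e^x])$. The term $d=0$ of \eqref{eq:Lambda} contributes $F_n(x)$. Each term with $d\ge1$ has total mass zero. It also has mass zero on $(0,\infty)$, since $T_\jj(0)=0$, and so it has no atom at $0$.

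The Fourier--Stieltjes transform of $F_n$ on $\R$ is $\widehat F_n(t):=\cG_n(\ii t)r_n(\ii t)^n$. By Lemma~\ref{lem:beta}, $F_n$ has any prescribed number of derivatives when $n$ is large. Since $P_l(0)=0$, Fourier inversion bounds the error in \eqref{eq:law} by
\[
\frac1{2\pi}\int_\R\left|\widehat\Lambda_n(\ii t)-\widehat F_n(t)\Bigl(1+\sum_{l=1}^{A-1}\frac{P_l(\ii t)}{n^l}\Bigr)\right|\frac{\mathrm dt}{|t|}.
\]
By \eqref{eq:mellin}, \eqref{eq:beta1} and \eqref{eq:beta2}, the range $|t|\le R$ contributes
\[
\ll n^{-A}\int_\R\cB_n(t)(1+|t|)^{202A}\dd t\ll n^{-A}.
\]
By \eqref{eq:global} and \eqref{eq:beta3}, the range $|t|>R$ contributes $O(R^{-D})$. This proves \eqref{eq:law}.

For $|t|\le1$, \eqref{eq:modgauss} and \eqref{eq:rn} give
\[
\widehat F_n(t)=((n-1)!)^{\ii t/2}\,n^{-t^2/4}\bigl(1+O(|t|+n^{-1})\bigr).
\]
For $|t|\ge1$, we have $\widehat F_n(t)\ll n^{-1/4}|t|^{-3}$ by \eqref{eq:beta2}. Fourier inversion then yields
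\[
\sup_xF_n'(x)=\frac1{\sqrt{\pi\log n}}+O\left(\frac1{\log n}\right),
\qquad
\sup_x|F_n''(x)|\ll\frac1{\log n}.
\]
Since $P_1(-\mathrm d/\mathrm dx)F_n=\frac{\kappa^2}{16}(F_n''+2F_n')$, the case $A=2$ of \eqref{eq:law} gives \eqref{eq:kolmogorov}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:benford}]
The indicator of the set $\{x>0:\{\log_b(Nx)\}\in I\}$ has variation $O(L)$ on $[\e^{-L},\e^L]$. By Lemma~\ref{lem:transfer}, we may replace the law of $|\det M_n|$ by $\Lambda_n$, with an error of at most $\e^{-L/5}$.

Consider the image on $\R/\mathbb Z$ of the restriction of $\Lambda_n$ to $(0,\infty)$, under the map $x\mapsto\log_bx$. Its Fourier coefficients are $\widehat\Lambda_n(\ii m\tau)$ for $m\in\mathbb Z$. For $m=0$, we have $\widehat\Lambda_n(0)=\Pp(X\ne0)^n=1+O(\e^{-cn})$. By \eqref{eq:global}, \eqref{eq:beta3}, and \eqref{eq:beta2} applied with $2\tau$,
\[
\sum_{|m|\ge2}|\widehat\Lambda_n(\ii m\tau)|\ll n^{-\tau^2}.
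\]
The image therefore has density
\[
1+2|\widehat\Lambda_n(\ii\tau)|\cos(2\pi x-\vartheta_n)+O(n^{-\tau^2})
\]
for some real $\vartheta_n$. For every $\vartheta$, the supremum of $|\int_I\cos(2\pi x-\vartheta)\dd x|$ over intervals $I\subset[0,1)$ equals $1/\pi$. Finally, \eqref{eq:mellin}, \eqref{eq:modgauss} and \eqref{eq:rn} give
\[
|\widehat\Lambda_n(\ii\tau)|\sim|\Phi(\ii\tau)|\,\e^{-\kappa\tau^2/8}\,n^{-\tau^2/4}.
\]
As $\Phi(\ii\tau)\ne0$, the theorem follows.
\end{proof}

\end{document}
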